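\documentclass[oneside, reqno]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}

\title[Restricted QUE on all geodesics]{Plane wave analysis of Eisenstein series and restricted quantum unique ergodicity on all geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
In this paper, we determine the mass of the Eisenstein series $E_T=E(\cdot,\frac12+iT)$ for $\mathrm{SL}_2(\Z)$ on every geodesic segment $I$. We prove unconditionally that
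$$\int_I|E_T|^2=\frac{6}{\pi}\bigl(1+B(T)\bigr)|I|\log T+o(\log T).$$
Here $B=0$, so that restricted quantum unique ergodicity holds, unless the geodesic is closed or joins two cusps. In these two cases $B$ is an explicit Hecke eigenvalue. Such a formula was known, by work of Young, for geodesics ending in a cusp. We also obtain the optimal restriction bound $O(\log T)$ uniformly in the segment. The main tool is an approximation of $E_T$, along the geodesic, by plane waves with well separated directions.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{The restricted QUE problem for Eisenstein series}

How the mass of a Laplace eigenfunction spreads at high frequency is a basic question of arithmetic quantum chaos, see \cite{RS94}. Let $\HH$ be the upper half-plane, $d\mu=y^{-2}dx\,dy$, and let $E_T(z)=E(z,\frac12+iT)$ be the Eisenstein series for $\mathrm{SL}_2(\Z)$. Luo and Sarnak \cite{LS95} proved quantum unique ergodicity (QUE) for this family: with the constant as in \cite{You16},
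\begin{equation}\label{LS}
\int\Psi|E_T|^2d\mu=\frac6\pi\log T\int\Psi\,d\mu+o(\log T),\qquad \Psi\in C_c^\infty(\HH).
\end{equation}
The \emph{restricted QUE problem} asks whether \eqref{LS} survives when $d\mu$ is replaced by arc length on a fixed geodesic.

Restrictions to geodesics have been studied extensively. For an eigenfunction of frequency $T$ on a compact surface, the mass on a geodesic segment is $O(T^{1/2})$ \cite{Rez04, BGT07}. Marshall \cite{Mar16} lowered the exponent to $\frac37+\epsilon$ for Hecke--Maass forms on compact arithmetic surfaces, and much stronger bounds are known on special geodesics of the modular surface \cite{GRS13, Ali22}. Asymptotic formulas along density one subsequences hold under an asymmetry condition on the curve \cite{TZ13, DZ13}.

An asymptotic formula for all $T$ is harder. Young proved one for $E_T$ on the imaginary axis \cite{You16}, and then on every vertical line \cite{You18}. These are the closest predecessors of our work. They show that the answer depends on the arithmetic of the line: an oscillating Hecke factor appears when its foot is rational. Both proofs start from the Fourier expansion at the cusp where the geodesic ends. They therefore leave open all geodesics with two irrational endpoints, and in particular all closed geodesics.

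In this paper, we solve the problem for every geodesic. Write $\lambda_T(m)=\sum_{de=m}(d/e)^{iT}$ for the Hecke eigenvalues of $E_T$, and put $\lambda_T(p^{-1})=0$.

\begin{definition}\label{def:rational}
A geodesic $\gamma$ in $\HH$ is rational if it has an equation $a|z|^2+b\,\mathrm{Re}(z)+c=0$ with integers satisfying $\gcd(a,b,c)=1$. In this case let $D=b^2-4ac$, let $n=D$ if $b$ is odd and $n=D/4$ if $b$ is even, and set
\begin{equation}\label{defB}
B_\gamma(T)=\prod_{p^k\parallel n}\frac{\lambda_T(p^k)-p^{-1}\lambda_T(p^{k-2})}{p^{k/2}(1+p^{-1})}.
\end{equation}
If $\gamma$ is not rational, set $B_\gamma(T)=0$.
\end{definition}

The rational geodesics are the lifts of closed geodesics (when $D$ is not a square) and the geodesics joining two cusps (when $D$ is a square).

\begin{theorem}\label{main}
Let $\gamma:\R\to\HH$ be any unit speed geodesic, $\psi\in C_c^\infty(\R)$ and $\alpha\in\R$. As $T\to\infty$,
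\begin{equation}\label{eq:main}
\int_\R\psi(r)E_T(\gamma(r))\overline{E_T\bigl(\gamma(r+\tfrac{\alpha}{T})\bigr)}\,dr=\frac6\pi\bigl(1+B_\gamma(T)\bigr)J_0(\alpha)\log T\int_\R\psi(r)\,dr+o(\log T),
\end{equation}
where $J_0$ is the Bessel function.
\end{theorem}

\begin{corollary}\label{cor}
Let $I$ be a segment of positive length $|I|$ on any geodesic $\gamma$.
\begin{enumerate}[label=\textnormal{(\arabic*)}]
\item We have $\int_I|E_T|^2=\frac6\pi(1+B_\gamma(T))|I|\log T+o(\log T)$. The analogue of \eqref{LS} holds on $\gamma$ if and only if $\gamma$ is not rational.
\item After multiplying $E_T$ by a nonzero constant that makes it real, its number of sign changes on $I$ tends to infinity with $T$.
\end{enumerate}
\end{corollary}

\begin{remark}
We have $B_\gamma=1$ if $n=1$, and $|B_\gamma(T)|\le B_\gamma(0)<1$ if $n>1$. Thus the main term in \textnormal{(1)} always has order $\log T$. On the shortest closed geodesic of the modular surface, where $D=5$, we get
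$$1+B_\gamma(T)=1+\tfrac{\sqrt5}{3}\cos(T\log5).$$
For the vertical line $2x=a/p$ with $p\nmid a$ prime, we get $B_\gamma(T)=(1+2\cos(2T\log p)-p^{-1})/(p+1)$. This is Young's factor. The introduction of the arXiv version of \cite{You18} prints the angle as $T\log p$; the doubled angle can be confirmed from the Euler factor at $p$ of $\sum\lambda_T(m)^2m^{-w}$.
\end{remark}

The proof also gives an optimal restriction bound which is uniform in the geodesic.

\begin{theorem}\label{uniform}
Fix a compact set $\mathcal K\subset\HH$ and $l>0$. Uniformly for all geodesic segments $I\subset\mathcal K$ of length $l$,
$$\int_I|E_T|^2\le\Bigl(\frac{12}{\pi}+o(1)\Bigr)\,l\log T.$$
\end{theorem}

The constant is attained on the imaginary axis. For a general geodesic, we are not aware of an earlier bound even of size $T^{\epsilon}$.

On vertical lines, \cite{You18} saves a power of $\log T$ in the error term, uniformly in the line; we obtain no rate. The shift $\alpha/T$ and its use for sign changes are taken from \cite{JY19, You18}. For Hecke--Maass cusp forms, which we do not treat, restricted QUE has been studied under the generalized Lindel\"of hypothesis, by Humphries \cite{Hum23} on closed geodesics and by Sun and Zhang \cite{SZ26} in the vertical case. Our results use no hypothesis on $L$-functions and no Diophantine condition on $\gamma$.

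\subsection{Approximation by separated plane waves}\label{sec:approx}

Put $s=\frac12+iT$ and $L=\log T$. For $m=(c,d)$ let $Q_z(m)=|cz+d|^2/\mathrm{Im}(z)$. We call $z\mapsto Q_z(m)^{-s}$ a \emph{plane wave}. Formally, $\zeta(2s)E_T$ is the sum of these waves over $m\in(\Z^2\setminus\{0\})/\pm$, and $\sum_m$ will always denote this range. On Schottky surfaces for which the analogous series converges, it can be integrated termwise along a geodesic, as was done by Jakobson and Naud \cite{JN15}. Here it diverges, and we look for a substitute.

Let $\delta>0$ be small. Fix $W\in C_c^\infty((\delta,1-\delta))$ with $0\le W\le1$ and $W=1$ on $[2\delta,1-2\delta]$, and define
\begin{equation}\label{defU}
U(z)=\frac1{\zeta(2s)}\sum_mW\Bigl(\frac{\log Q_z(m)}{L}\Bigr)Q_z(m)^{-s}.
\end{equation}
Let $\varphi_T$ be the scattering coefficient, so that $|\varphi_T|=1$ and $E_T=\varphi_T\overline{E_T}$.

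\begin{theorem}\label{approx}
There is an absolute $\delta_0>0$ such that, for $0<\delta\le\delta_0$ and real $\chi\in C_c^\infty(\R)$,
$$\int_\R\chi(r)^2\bigl|(E_T-U-\varphi_T\overline U)(\gamma(r))\bigr|^2dr\le\bigl(C_\chi\delta+o(1)\bigr)L.$$
The constant $C_\chi$ depends only on $\chi$, and the estimate is uniform for $\gamma(0)$ in a compact set.
\end{theorem}

Three comments explain how this is proved and used.
\begin{enumerate}
\item The cutoff in \eqref{defU} is smooth on the logarithmic scale. Hence $U$ is essentially an average of the $E_t$ with $t$ very close to $T$. A two-parameter form of \eqref{LS} then shows that the difference is small in a thin tube around $\gamma$. A local estimate transfers this to $\gamma$ itself, except for the \emph{glancing} waves, which travel almost tangentially to $\gamma$.
\item The waves in $U$ have $Q_z(m)\le T^{1-\delta}$, so distinct directions are at distance $\gg T^{-1+\delta}$. Away from glancing, two of them correlate on $\gamma$ only if their directions are equal, or are nearly mirror images in $\gamma$.
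\item If $\gamma$ is rational, the mirror pairs produce $B_\gamma(T)$. Otherwise they have density zero, by a consequence of Ratner's theorems.
\end{enumerate}

\subsection{Lattice sums in thin sectors}

For a rational geodesic, the glancing waves correspond to the range in which the conductor of the associated $L$-functions drops. This range takes up the main part of \cite{You18}. On a general geodesic there are no $L$-functions. We reduce the matter to sums $\sum|v|^{-2iT}$ over the points of an arbitrary unimodular lattice in a thin sector, and obtain a power saving on average over the sectors (Lemma \ref{sector}). The method is classical: Dirichlet approximation of the direction, followed by van der Corput's estimates along lattice lines. The same lemma shows that $U$ and $\overline U$ are almost orthogonal on $\gamma$.

\section{Preliminaries}

\subsection{Notations}

We fix a real $\chi\in C_c^\infty((-r_0,r_0))$ and $\alpha\in\R$, and write $r'=r+\alpha/T$. The norm $\|\cdot\|$ is that of $L^2(\R)$; inside it, functions on $\HH$ are restricted to $\gamma$. We write $\gamma(r)=g\cdot ie^r$, with $g$ in a fixed compact subset of $\mathrm{SL}_2(\R)$. The parameter $T$ is large, and $A$ is an arbitrary positive constant. Unless stated otherwise, implied constants may depend on these fixed data, on $W$, and on the exponents $\delta,\beta,\nu$. All estimates, including the $o$-terms, are uniform in $g$, except for those in \S\ref{sec:rat} and \S\ref{sec:irr} and their consequences.

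Let $\Lambda=\Z^2g$, a unimodular lattice of row vectors whose nonzero elements satisfy $|v|\gg1$. We represent $\pm v$ by the vector with argument $\theta(v)\in[0,\pi)$, and let $\cP$ be the set of primitive representatives. For $v=mg=(v_1,v_2)$ we have
$$Q_r(v):=Q_{\gamma(r)}(m)=v_1^2e^r+v_2^2e^{-r}=|v|^2q_r(\sigma(v)),$$
where $\sigma(v)=\cos^2\theta(v)$ and $q_r(\sigma)=\sigma e^r+(1-\sigma)e^{-r}$. The function $c_r(\sigma)=\partial_r\log q_r(\sigma)$ satisfies
\begin{equation}\label{cr}
\partial_\sigma c_r(\sigma)=\frac{2}{q_r(\sigma)^2},\qquad 1-c_r(\sigma)^2=\frac{4\sigma(1-\sigma)}{q_r(\sigma)^2}.
\end{equation}
Since determinants of lattice vectors are integers, distinct $u,u'\in\cP$ satisfy
\begin{equation}\label{sep}
|\sin(\theta(u)-\theta(u'))|\ge|u|^{-1}|u'|^{-1}.
\end{equation}

\begin{lemma}\label{count}
Consider the $u\in\cP$ with $|u|\le2T$ and with direction in a given arc of $\R/\pi\Z$ of length $\vartheta$. After a shortest one is removed, they satisfy $\sum|u|^{-2}\ll\vartheta L$. In particular $\sum_{u\in\cP,\,|u|\le2T}|u|^{-2}\ll L$.
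\end{lemma}

\begin{proof}
By \eqref{sep}, each remaining vector has $|u|^2\ge1/\vartheta$, and at most $1+4\vartheta Y^2$ of them have $Y\le|u|<2Y$. Sum over dyadic $Y$.
\end{proof}

\subsection{Eisenstein series and Epstein zeta functions}

We use the following consequences of the Vinogradov--Korobov estimates \cite[\S8.5]{IK04}:
\begin{equation}\label{VK}
\zeta(w)^{\pm1}\ll\log|\mathrm{Im}\,w|,\qquad \frac{\zeta'}{\zeta}(w)\ll(\log|\mathrm{Im}\,w|)^{3/4}\qquad(\mathrm{Re}\,w\ge1,\ |\mathrm{Im}\,w|\ge10).
\end{equation}
Let $\zeta^*(w)=\pi^{-w/2}\Gamma(w/2)\zeta(w)$, so that $\varphi_t=\zeta^*(1-2it)/\zeta^*(1+2it)$. By Stirling's formula and \eqref{VK},
\begin{equation}\label{phase}
\frac{d}{dt}\arg\varphi_t=-2L+O(L^{3/4})\qquad(T/2\le t\le2T).
\end{equation}
Also, \eqref{VK} gives
\begin{equation}\label{zetaratio}
\frac{\zeta(2s+2i\xi/L)}{\zeta(2s)}=1+O(L^{-1/10})\qquad(|\mathrm{Re}\,\xi|\le L^{1/10},\ -1\le\mathrm{Im}\,\xi\le0).
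\end{equation}

The Epstein zeta function $Z(z,w)=\zeta(2w)E(z,w)=\sum_mQ_z(m)^{-w}$ has a single pole, at $w=1$, with residue $\pi/2$. The function $\pi^{-w}\Gamma(w)Z(z,w)$ is invariant under $w\mapsto1-w$. Hence
$$Z(z,\tfrac12+it)=\varepsilon_t\,Z(z,\tfrac12-it),\qquad\varepsilon_t=\pi^{2it}\,\Gamma(\tfrac12-it)/\Gamma(\tfrac12+it).$$
Let $z$ range over a compact set. Then $Z$ has polynomial growth in vertical strips, and the convexity bound gives $Z(z,w)\ll(1+|w|)^{1-\mathrm{Re}\,w+\epsilon}$ in the critical strip, away from the pole. The approximate functional equation \cite[\S5.2]{IK04} reads
\begin{equation}\label{AFE}
Z(z,s)=\Sigma(z)+\varepsilon_T\overline{\Sigma(z)}+O(T^{-A}),\qquad\Sigma(z)=\sum_mV(Q_z(m))Q_z(m)^{-s}.
\end{equation}
Here $V(x)=\frac1{2\pi i}\int_{(2)}(\pi x)^{-w}\frac{\Gamma(s+w)}{\Gamma(s)}e^{w^2}\frac{dw}{w}$ satisfies
$$(x\partial_x)^kV(x)\ll_k(1+x/T)^{-A},\qquad V(x)=1+O((x/T)^{1/4}).$$

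\begin{lemma}[Duality]\label{dual}
Let $f$ be real and lie in a bounded subset of $C_c^\infty([1,4])$, and let $1\le N\le T$. Put
$$Z_N(z)=\sum_mf\Bigl(\frac{Q_z(m)}{N}\Bigr)Q_z(m)^{-s},\qquad Z_N^\flat(z)=\sum_mf\Bigl(\frac{T^2}{\pi^2NQ_z(m)}\Bigr)Q_z(m)^{-s}.$$
Then $Z_N=\varepsilon_T\overline{Z_N^\flat}+O(T^{-1/3})$ on compact sets.
\end{lemma}

\begin{proof}
Let $\tilde f$ be the Mellin transform of $f$. Mellin inversion and a contour shift give
$$Z_N=\frac1{2\pi}\int_\R\tilde f(i\tau)N^{i\tau}Z(z,s+i\tau)\,d\tau,\qquad\overline{Z_N^\flat}=\frac1{2\pi}\int_\R\tilde f(i\tau)\Bigl(\frac{\pi^2N}{T^2}\Bigr)^{i\tau}Z(z,1-s-i\tau)\,d\tau,$$
up to residues of size $O(T^{-A})$. By Stirling's formula, $\varepsilon_{T+\tau}=\varepsilon_T(T/\pi)^{-2i\tau}+O((1+\tau^2)/T)$. Now apply the functional equation and the convexity bound.
\end{proof}

\subsection{Mass in a thin tube}

\subsubsection{A two-parameter QUE formula}

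The next result is a variant of the theorem of Luo and Sarnak. For $t_1=t_2$ it is essentially \cite[Proposition 1.6]{You16}.

\begin{proposition}\label{gram}
There is an absolute $\delta_0\in(0,\frac1{10})$ with the following property. Let $T^{-\delta_0}\le\ell\le1$. Let $\Psi\ge0$ be supported in a fixed compact subset of $\HH$, with $\int\Psi\,d\mu\asymp\ell$ and $\|\Psi\|_{C^k}\ll_k\ell^{-k}$ for all $k$. Put $\langle f_1,f_2\rangle_\Psi=\int\Psi f_1\overline{f_2}\,d\mu\big/\int\Psi\,d\mu$. Then for $t_1,t_2\in[T/2,2T]$ with $|t_1-t_2|\le1$,
$$\langle E_{t_1},E_{t_2}\rangle_\Psi=\frac3\pi L\int_0^2e^{-i(t_1-t_2)Lx}dx+O(L^{3/4}).$$
\end{proposition}

\begin{proof}
Write $a=t_1-t_2$ and $b=t_1+t_2$. By continuity we may assume $a\ne0$. Put
$$\mathcal E=E(\cdot,1+ia)+\varphi_{t_1}\overline{\varphi_{t_2}}E(\cdot,1-ia)+\overline{\varphi_{t_2}}E(\cdot,1+ib)+\varphi_{t_1}E(\cdot,1-ib).$$
Comparing constant terms shows that $F=E_{t_1}\overline{E_{t_2}}-\mathcal E$ is bounded on $\mathrm{SL}_2(\Z)\backslash\HH$. We compute its spectral coefficients with Zagier's regularized integrals \cite{Zag81}; see also \cite[\S4.3]{MV10}. The regularized integrals of single Eisenstein series and of products of two that occur here all vanish. So $\langle F,1\rangle=0$, and Zagier's formula for three Eisenstein series gives
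$$|\langle F,E_\tau\rangle|=\frac{\prod_\pm|\zeta^*(\frac12+i(\tau\pm a))\,\zeta^*(\frac12+i(\tau\pm b))|}{|\zeta^*(1+2it_1)\zeta^*(1+2it_2)\zeta^*(1+2i\tau)|}.$$
Let $f$ be an $L^2$-normalized Hecke--Maass cusp form with parameter $\tau>0$ and first Fourier coefficient $\rho_f\ll\tau^{O(1)}e^{\pi\tau/2}$, and let $L^*$ denote its completed $L$-function. Unfolding gives $\langle F,f\rangle=0$ for odd $f$, and for even $f$
$$|\langle F,f\rangle|\ll\frac{|\rho_f\,L^*(\frac12+ia,f)\,L^*(\frac12+ib,f)|}{|\zeta^*(1+2it_1)\zeta^*(1+2it_2)|}.$$
In both cases Stirling's formula produces the exponential factor
$$\exp\Bigl(\frac\pi2\bigl(|\tau|+b-\max(|a|,|\tau|)-\max(b,|\tau|)\bigr)\Bigr)\le1$$
and a polynomial factor $\ll(1+|\tau|)^{O(1)}T^{-1/2}$. We insert \eqref{VK}, Weyl's bound for $\zeta$, and the bound $L(\frac12+it,f)\ll(\tau+|t|)^{1/3+\epsilon}$ of \cite{JM05}. All these coefficients are then $\ll(1+|\tau|)^{O(1)}T^{-1/7}$.

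The $k$-th power of the Laplacian of the automorphization of $\Psi$ has $L^2$-norm $O(\ell^{-2k})$. Parseval's formula, Cauchy--Schwarz and Weyl's law therefore give $\int\Psi F\,d\mu\ll\ell^{-A_0}T^{-1/7}$ for an absolute $A_0$. This is $O(\ell)$ if $\delta_0$ is small enough.

It remains to integrate $\mathcal E$. The functions $E(\cdot,1\pm ib)$ are $O(T)$ on the support of $\Psi$ and have eigenvalue of size $T^2$. By Green's formula they contribute $O(\ell^{-2}T^{-1})=O(\ell)$. Since $E(z,1+w)=\frac3{\pi w}+O(1)$ for $|w|\le1$ on the imaginary axis, \eqref{phase} shows that the other two terms add up to
$$\frac3\pi\cdot\frac{1-\varphi_{t_1}\overline{\varphi_{t_2}}}{ia}+O(1)=\frac3\pi\cdot\frac{1-e^{-2iaL}}{ia}+O(L^{3/4}).\qedhere$$
\end{proof}

\subsubsection{From the tube to the geodesic}

Let $(r,\rho)$ be Fermi coordinates around $\gamma$, so that
$$d\mu=\cosh\rho\,dr\,d\rho,\qquad\Delta=\partial_\rho^2+\tanh\rho\,\partial_\rho+\cosh^{-2}\rho\,\partial_r^2.$$
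Put $\cD=\Delta+\frac14+T^2$. It is a familiar principle that the transversal part of a restriction is controlled by the nearby mass, see for instance \cite{CTZ13}. We need it for shrinking tubes.

\begin{lemma}\label{trace}
Let $T^{-1/4}\le\ell\le\frac12$ and $\mathcal T=\{|r|\le r_0+1,\ |\rho|\le2\ell\}$. Let $\Pi$ be the projection of $L^2(\R)$ onto the frequencies $\kappa$ with $\kappa^2\le T^2(1-\ell^2)$. For every smooth $f$ on $\HH$,
$$\|\Pi(\chi f)\|^2\ll\frac1\ell\int_{\mathcal T}\bigl(|f|^2+T^{-2}|\cD f|^2\bigr)d\mu,$$
with an implied constant depending only on $\chi$ and $r_0$.
\end{lemma}

\begin{proof}
Let $y(\rho)$ and $h(\rho)$ be the Fourier transforms in $r$, at such a frequency $\kappa$, of $(\cosh\rho)^{1/2}\chi f$ and $(\cosh\rho)^{1/2}\cD(\chi f)$. Then
$$y''+Py=h,\qquad P(\rho)=\omega^2+(\kappa^2+\tfrac14)\tanh^2\rho,\qquad\omega^2=T^2-\kappa^2-\tfrac14\gg T^2\ell^2.$$
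For $|\rho|\le\ell$ we have $P\asymp\omega^2$ and $P'\ll\omega^2/\ell$. The energy $e=|y|^2+|y'|^2/P$ therefore satisfies
$$|e'|=\Bigl|\frac{2\,\mathrm{Re}(h\overline{y'})}{P}-\frac{P'|y'|^2}{P^2}\Bigr|\ll\frac e\ell+\frac{\ell|h|^2}{\omega^2}.$$
By Gronwall's inequality, $e(0)\ll e(\rho)+\ell\omega^{-2}\int_{-\ell}^\ell|h|^2$ for all $|\rho|\le\ell$. Next, test the equation against $\overline y$ times the square of a cutoff. Since $\ell\omega\gg1$, this gives
$$\int_{-\ell/2}^{\ell/2}|y'|^2\ll\int_{-\ell}^\ell\bigl(\omega^2|y|^2+\omega^{-2}|h|^2\bigr).$$
Averaging the bound for $e(0)$ over $|\rho|\le\ell/2$, we obtain
$$|y(0)|^2\ll\frac1\ell\int_{-\ell}^\ell\bigl(|y|^2+T^{-2}|h|^2\bigr)d\rho.$$
Integrate over $\kappa$ and note that $\cD(\chi f)\ll|\cD f|+|\nabla f|+|f|$. The same testing argument on $\mathcal T$ bounds the integral of $T^{-2}|\nabla f|^2$ over $\{|r|\le r_0,\ |\rho|\le\ell\}$ by a constant times $\int_{\mathcal T}(|f|^2+T^{-4}|\cD f|^2)d\mu$. The lemma follows.
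\end{proof}

\section{Plane wave analysis along a geodesic}

In this section, we group the plane waves into classes which cannot be told apart on $\gamma$. In \S3.1 we show that different classes are almost orthogonal, and in \S3.2 we find cancellation within a class. The two applications are given in \S3.3 and \S3.4.

\subsection{Cells and almost orthogonality}

\begin{definition}
Let $J=\lfloor T\rfloor$. For $0\le j<J$, consider the vectors with argument in $[0,\pi)$ and with $j/J\le\sigma(v)<(j+1)/J$, allowing $\sigma(v)=1$ when $j=J-1$. They form two sectors, according as $\theta(v)<\pi/2$ or not. We call these sectors the cells of index $j$.

For a cell $C$ of index $j=j(C)$, put $\mathfrak m(C)=\min(j+1,J-j)$ and let $w(C)$ be its angle. For $0<\beta\le\frac14$, a cell (or a vector in it) is $\beta$-glancing if $\mathfrak m(C)\le T^{1-\beta}$.
\end{definition}

From $\sigma=\cos^2\theta$ we get
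\begin{equation}\label{width}
w(C)\asymp(T\mathfrak m(C))^{-1/2},\qquad\sum_Cw(C)^2\ll\frac LT,\qquad\frac{w(C_2)}{w(C_1)}\ll(1+|j(C_1)-j(C_2)|)^{1/2}.
\end{equation}
The $\beta$-glancing cells have $w(C)\gg T^{-1+\beta/2}$, and their directions fill two arcs of $\R/\pi\Z$ of length $O(T^{-\beta/2})$. On all other cells, $w(C)\ll T^{-1+\beta/2}$ and $\sigma(1-\sigma)\gg T^{-\beta}$.

An \emph{amplitude} is a function $F(r,v)=F_0(r,\sigma(v),\log|v|)$ such that each derivative of $F_0$ is bounded independently of $T$, for $|r|\le r_0$ and in the range of $|v|$ considered. Suppose that $(x\partial_x)^kf\ll_k1$ for all $k\ge0$. Then both $f(Q_r(v))Q_r(v)^{-s}$ and the shifted wave $f(Q_{r'}(v))Q_{r'}(v)^{-s}$ are of the form $F(r,v)Q_r(v)^{-s}$ with $F$ an amplitude. For a set $\cS$ of cells and $Y\ge1$, define
$$S(F,\cS,Y)(r)=\sum_{C\in\cS}\sum_{\substack{v\in\Lambda\cap C\\Y\le|v|<2Y}}F(r,v)Q_r(v)^{-s},\qquad\cN(C,Y)=\frac1Y\sup_\Omega\Bigl|\sum_{v\in\Lambda\cap\Omega}|v|^{-2iT}\Bigr|.$$
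Here $\Omega$ runs over the sets given by restricting $v$ to a subsector of $C$ and $|v|$ to a subinterval of $[Y,2Y]$.

\begin{lemma}\label{orth}
For $\sigma_1,\sigma_2\in[0,1]$, $k\ge0$ and smooth $G$, we have
\begin{equation}\label{nonstat}
\int\chi(r)^2G(r)\Bigl(\frac{q_r(\sigma_1)}{q_r(\sigma_2)}\Bigr)^{-iT}dr\ll_k\frac{\|G\|_{C^k[-r_0,r_0]}}{(1+T|\sigma_1-\sigma_2|)^{k}}.
\end{equation}
Moreover, for amplitudes $F_1,F_2$,
\begin{equation}\label{bilinear}
\int\chi^2S(F_1,\cS_1,Y_1)\overline{S(F_2,\cS_2,Y_2)}\,dr\ll\sum_{C_1\in\cS_1}\sum_{C_2\in\cS_2}\frac{\cN(C_1,Y_1)\cN(C_2,Y_2)}{(1+|j(C_1)-j(C_2)|)^2}.
\end{equation}
In particular, $\|\chi S(F,\cS,Y)\|^2\ll\sum_{C\in\cS}\cN(C,Y)^2$.
\end{lemma}

\begin{proof}
We have $\log q_r(\sigma_1)-\log q_r(\sigma_2)=(\sigma_1-\sigma_2)h(r)$, where $h$ is the mean of $\partial_\sigma\log q_r$ between $\sigma_1$ and $\sigma_2$. All derivatives of $h$ are bounded, and $h'\asymp1$ by \eqref{cr}. Integration by parts gives \eqref{nonstat}.

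On a cell $C$ of index $j$, write $\sigma(v)=(j+\tau)/J$, where $\tau\in[0,1]$ is monotone in $\theta(v)$. Then
$$F(r,v)Q_r(v)^{-s}=q_r(j/J)^{-iT}\cdot Y^{-1}|v|^{-2iT}\cdot G(r,\tau,|v|/Y),$$
and all derivatives of $G$ are bounded because $T/J\ll1$. By partial summation in $\tau$ and $|v|$, the contribution of $C$ is $q_r(j/J)^{-iT}$ times a function of $r$ with $C^2$-norm $O(\cN(C,Y))$. Now apply \eqref{nonstat} with $k=2$.
\end{proof}

We record the trivial bounds. Call $C$ \emph{spread} at scale $Y$ if it contains two linearly independent lattice vectors of length at most $2Y$. Pick's theorem, applied to the convex hull of $0$ and all its lattice vectors of length at most $2Y$, then gives
\begin{equation}\label{spread}
\cN(C,Y)\ll w(C)Y.
\end{equation}
Otherwise call $C$ \emph{collinear}. Then either $\cN(C,Y)=0$, and we discard $C$, or these lattice vectors are multiples of a single $u_C\in\cP\cap C$, and
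\begin{equation}\label{collinear}
\cN(C,Y)\ll|u_C|^{-1}.
\end{equation}
Using \eqref{width} and Lemma \ref{count} for the first bound, and counting lattice points for the second, we get
\begin{equation}\label{trivial}
\sum_C\cN(C,Y)^2\ll L,\qquad\sum_C\cN(C,Y)\ll Y\qquad(1\le Y\ll T^{1/2}).
\end{equation}

\subsection{Cancellation inside a cell}

\begin{lemma}\label{vdC}
For each $\nu>0$ there is $\eta_*(\nu)>0$ with the following property. Let $T^\nu\le M\le T$ and $z\in\mathbb C$. Let $I$ be a real interval on which $M\le|z+x|\le2M$ and $|\arg(z+x)|\le1/L$. Then
$$\sum_{x\in I\cap\Z}|z+x|^{-2iT}\ll MT^{-\eta_*(\nu)}.$$
\end{lemma}

\begin{proof}
Choose $k\ge2$ with $M^{k-3/2}<T\le M^{k-1/2}$, so that $k\ll_\nu1$. The $k$-th derivative of $T\log|z+x|$ is $\pm(k-1)!\,T\,\mathrm{Re}(z+x)^{-k}$. On $I$ it has size $\lambda=TM^{-k}\in(M^{-3/2},M^{-1/2}]$. Put $K=2^{k-1}$. Since $|I|\ll M$, van der Corput's $k$-th derivative test \cite[Theorem 5.13]{Tit86} bounds the sum by a constant times
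$$1+M\lambda^{1/(2K-2)}+M^{1-2/K}\lambda^{-1/(2K-2)}.$$
As $2/K>3/(4K-4)$, this saves a power of $M$ which depends only on $k$.
\end{proof}

Taking $z=0$ and $M=Y/|u_C|$, we can improve \eqref{collinear} to
\begin{equation}\label{collinear2}
\cN(C,Y)\ll T^{-\eta_*(\nu)}|u_C|^{-1}\qquad\text{if }T^\nu\le Y/|u_C|\le T.
\end{equation}

\begin{lemma}[Sector lemma]\label{sector}
For each $0<\beta\le\frac14$ there is $\eta>0$ with the following property. Let $Y\le T^{1-\beta}$. For the cells with $w(C)Y^2\ge T^\beta$, there are numbers $e(C)\ge0$ such that
$$\cN(C,Y)\ll T^{-\eta}w(C)Y+e(C),\qquad\sum_Ce(C)^2\ll T^{-2\eta}.$$
\end{lemma}

\begin{proof}
Put $\eta_1=\eta_*(\beta/2)$, $\nu=\frac14\min(\eta_1,\beta)$, $K=T^\nu$ and $\eta_2=\eta_*(\nu)$. Write $w=w(C)$. Since $w\ll T^{-1/2}$, we may assume $Y\ge T^{1/4}$.

Let $C$ be collinear. If $Y/|u_C|<T^{\beta/2}$, then \eqref{collinear} gives $\cN(C,Y)\ll T^{-\beta/2}wY$, and we take $e(C)=0$. Otherwise we use \eqref{collinear2} and take $e(C)=T^{-\eta_1}/|u_C|$. The squares of these numbers add up to $O(T^{-2\eta_1}L)$.

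Now let $C$ be spread. For each direction $\theta\in[0,\pi)$, with unit vector $\mathbf e_\theta$, Minkowski's theorem provides a primitive $u=u(\theta)\in\Lambda$ with
$$0\le\langle u,\mathbf e_\theta\rangle\le\frac Y{2K},\qquad|\det(u,\mathbf e_\theta)|\le\frac{2K}Y.$$
We take the first such vector in a fixed enumeration, so that $u(\theta)$ is measurable. Then $M:=Y/|u|$ lies in $[K,T]$, and the angle between $u$ and $\mathbf e_\theta$ is $O(K/(Y|u|))$.

Let $\theta$ be a direction of $C$. Every $v\in C$ with $|v|\le2Y$ makes an angle $O(w+K/(Y|u|))$ with $u$, and so $\det(u,v)\ll|u|Yw+K$. The lattice points of a set $\Omega$ therefore lie on $O(|u|Yw+K)$ progressions $v_0+\Z u$. On the part of the line $v_0+xu$ inside $C$, the length $|v|$ increases with $x$, so $\Omega$ cuts out an interval of $x$. Identify $\R^2$ with $\mathbb C$ and apply Lemma \ref{vdC} with $z=v_0/u$. We obtain
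\begin{equation}\label{lines}
\cN(C,Y)\ll\Bigl(wY+\frac K{|u|}\Bigr)\cdot\begin{cases}T^{-\eta_2}&\text{always},\\T^{-\eta_1}&\text{if }M\ge T^{\beta/2}.\end{cases}
\end{equation}

Suppose that $M<T^{\beta/2}$ for some direction of $C$. Then $K/|u|=KM/Y\le wY$, and we take $e(C)=0$. Otherwise the second bound in \eqref{lines} holds for every direction of $C$. Together with \eqref{spread}, it allows the choice
$$e(C)=\min\Bigl(wY,\ T^{-\eta_1}K\inf_\theta|u(\theta)|^{-1}\Bigr),\qquad\text{for which}\quad e(C)^2\le T^{-\eta_1}KY\int\frac{d\theta}{|u(\theta)|}.$$
The infimum and the integral are over the directions of $C$. A given $u$ equals $u(\theta)$ only on a set of measure $O(K/(Y|u|))$. Summing over the spread cells, we find
$$\sum e(C)^2\ll T^{-\eta_1}K^2\sum_{u\in\cP,\,|u|\le Y}|u|^{-2}\ll T^{-\eta_1/2}L.$$
The lemma follows with $\eta=\min(\beta/2,\eta_2,\eta_1/5)$.
\end{proof}

\subsection{Upper bound for the glancing waves}

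\begin{proposition}\label{glancing}
For each $0<\beta\le\frac14$ there is $\eta>0$ such that
$$\sum_{C\ \beta\text{-glancing}}\cN(C,Y)^2\ll T^{-\eta}\qquad(T^{\beta/8}\le Y\le T^{1/2+\eta}).$$
\end{proposition}

\begin{proof}
Suppose first that $Y^2\ge T^{1-\beta/4}$. The glancing cells have $w(C)Y^2\gg T^{\beta/4}$. We apply Lemma \ref{sector} with $\beta/5$ in place of $\beta$, and call its exponent $\eta_0$. By \eqref{width}, the sum is $\ll T^{-2\eta_0}(Y^2L/T+1)$. This suffices if $\eta\le\min(\eta_0/2,1/4)$.

Suppose next that $Y^2<T^{1-\beta/4}$. By \eqref{spread} and \eqref{width}, the spread cells contribute $O(T^{-\beta/4}L)$. By \eqref{collinear} and Lemma \ref{count}, the collinear cells contribute $O(T^{-\beta/2}L)$, apart from at most one cell in each of the two glancing arcs. For such a cell, either $|u_C|\ge Y^{1/2}$ and we use \eqref{collinear}, or $Y/|u_C|\ge T^{\beta/16}$ and we use \eqref{collinear2}. Both save a power of $T$.
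\end{proof}

\begin{corollary}\label{glancingE}
Let $U^{\mathrm{gl}}$ and $\Sigma^{\mathrm{gl}}$ be the parts of the sums in \eqref{defU} and \eqref{AFE} that come from $\delta$-glancing vectors. Then
$$\|\chi U^{\mathrm{gl}}\|=o(1),\qquad\|\chi\Sigma^{\mathrm{gl}}\|\ll|\zeta(2s)|.$$
\end{corollary}

\begin{proof}
Recall that $|\zeta(2s)|\gg1/L$. Put $Y_0=T^{\delta/8}$. By Lemma \ref{orth} and Proposition \ref{glancing}, each of the $O(L)$ dyadic ranges with $Y_0\le|v|\le T^{1/2+\eta}$ contributes a negative power of $T$. This covers all of $U^{\mathrm{gl}}$. In $\Sigma^{\mathrm{gl}}$, longer vectors are negligible by the decay of $V$.

By \eqref{sep}, each glancing arc contains at most one $u\in\cP$ with $|u|<Y_0$. Its multiples of length less than $Y_0$ contribute
$$Q_r(u)^{-s}\sum_{k<Y_0/|u|}k^{-2s}+O(T^{-1/5}).$$
If $|u|>Y_0^{1/2}$, this is $O(LY_0^{-1/2})$. Otherwise we use $\zeta(2s)=\sum_{k\le T}k^{-2s}+O(1/T)$ from \cite[Theorem 4.11]{Tit86}. Lemma \ref{vdC} and partial summation show that the sum over $k$ equals $\zeta(2s)+O(LT^{-\eta_*(\delta/16)})$.
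\end{proof}

\subsection{Orthogonality to the conjugate waves}

\begin{proposition}\label{cross}
We have $\int\chi(r)^2\,U(\gamma(r))\,U(\gamma(r'))\,dr=o(1)$.
\end{proposition}

\begin{proof}
By a smooth dyadic partition, $\zeta(2s)U$ is a sum of $O(L)$ functions $Z_N$ as in Lemma \ref{dual}, with $T^\delta/4\le N\le T^{1-\delta}$. It suffices to save a power of $T$ in $\int\chi^2Z_{N_1}Z_{N_2}\,dr$, where $N_1\le N_2$ and each factor is evaluated at $\gamma(r)$ or $\gamma(r')$.

The function $Z_{N_1}$ is a sum of $O(1)$ sums $S(F,\cS,Y_1)$ with $Y_1\asymp N_1^{1/2}$. Likewise $Z^\flat_{N_2}$ is a sum of $O(1)$ sums $S(F,\cS,Y_2)$ with $Y_2\asymp TN_2^{-1/2}$. We have
$$Y_1Y_2\ll T,\qquad Y_2\ll T^{1-\delta/2},\qquad w(C)Y_2^2\gg T/N_2\ge T^\delta\quad\text{for every cell }C.$$
So Lemma \ref{sector}, with parameter $\delta/3$, applies at scale $Y_2$ to all cells. Let $\eta$ be its exponent, and put $\beta=\min(\delta,\eta)$.

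By Proposition \ref{glancing}, the norm of the $\beta$-glancing part of $\chi Z_{N_1}$ is at most a negative power of $T$. By \eqref{trivial}, $\|\chi Z_{N_2}\|\ll L^{1/2}$. We may therefore replace $Z_{N_1}$ by its non-glancing part. After that, Lemma \ref{dual} and \eqref{trivial} let us replace $Z_{N_2}$ by $\varepsilon_T\overline{Z_{N_2}^\flat}$, at a cost $O(T^{-1/3}L^{1/2})$. By \eqref{bilinear}, what remains is bounded by $O(1)$ sums
$$\sum_{C_1\text{ non-glancing}}\ \sum_{C_2}\frac{\cN(C_1,Y_1)\bigl(T^{-\eta}w(C_2)Y_2+e(C_2)\bigr)}{(1+|j(C_1)-j(C_2)|)^2}.$$
Here $w(C_2)\ll T^{-1+\beta/2}(1+|j(C_1)-j(C_2)|)^{1/2}$ by \eqref{width}. Using \eqref{trivial}, and Cauchy--Schwarz for the terms with $e(C_2)$, we bound this by
$$T^{-\eta-1+\beta/2}Y_1Y_2+L^{1/2}T^{-\eta}\ll T^{-\eta/2}.\qedhere$$
\end{proof}

\section{Application to the restricted QUE problem}

\subsection{Proof of Theorem \ref{approx}}

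Let $\delta_0$ be as in Proposition \ref{gram}. Put $\ell=T^{-\delta}$ and $R=E_T-U-\varphi_T\overline U$. Write
$$W(x)=\int_\R\widehat W(\xi)e^{-i\xi x}d\xi.$$
The function $\widehat W$ is entire, and $\widehat W(\xi)\ll e^{|\mathrm{Im}\,\xi|}(1+|\xi|)^{-A}$.

\subsubsection{The transversal frequencies}

Choose $\Psi=\Psi_0(r)\Psi_1(\rho/\ell)$, with fixed bump functions $\Psi_0,\Psi_1\ge0$ such that $\Psi\ge1$ on the tube $\mathcal T$ of Lemma \ref{trace}. Insert the Fourier integral for $W$ into \eqref{defU} on the line $\mathrm{Im}\,\xi=-L$, where the sum over $m$ converges absolutely, and move back to the real line. This gives
$$\zeta(2s)U(z)=\int_\R\widehat W(\xi)\,Z(z,s+i\xi/L)\,d\xi+\mathfrak r_T,$$
where the residue $\mathfrak r_T=O(T^{-A})$ is independent of $z$.

For $t\in[T/2,2T]$, Proposition \ref{gram} and \eqref{VK} give $\|E_t\|_\Psi\ll L^{1/2}$ and $\|Z(\cdot,\frac12+it)\|_\Psi\ll L^{3/2}$. For other $t$ we have the convexity bound. Since $\widehat W$ decays rapidly, the range $|\xi|>L^{1/10}$ contributes $O(L^{-A})$ to $\|U\|_\Psi$. In the remaining range we use \eqref{zetaratio}, and also
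$$\varphi_T\overline{E_{T+\xi/L}}=\varphi_T\overline{\varphi_{T+\xi/L}}\,E_{T+\xi/L}=\bigl(e^{2i\xi}+O(L^{-1/10})\bigr)E_{T+\xi/L},$$
which follows from \eqref{phase}. As $\overline{\widehat W(\xi)}=\widehat W(-\xi)$, we find that
$$R=E_T-\int_{|\xi|\le L^{1/10}}\bigl(\widehat W(\xi)+\widehat W(-\xi)e^{2i\xi}\bigr)E_{T+\xi/L}\,d\xi$$
up to an error of norm $o(L^{1/2})$ for $\|\cdot\|_\Psi$. Proposition \ref{gram} now yields
$$\|R\|_\Psi^2=\frac3\pi L\int_0^2\bigl(1-W(x)-W(2-x)\bigr)^2dx+o(L)\le\frac{24}\pi\delta L+o(L).$$

The operator $\cD$ multiplies $Z(\cdot,s+i\xi/L)$ by $T^2-(T+\xi/L)^2\ll(1+\xi^2)T/L$. The same splitting of the integral therefore gives $\|\cD R\|_\Psi\le2\|\cD U\|_\Psi\ll TL^{-1/2}$. By Lemma \ref{trace},
\begin{equation}\label{transversal}
\|\Pi(\chi R)\|^2\le(C_\chi\delta+o(1))L.
\end{equation}

\subsubsection{The remaining frequencies}

Let $v$ be a vector which is not $\delta$-glancing. By \eqref{cr}, there is a constant $c_0>0$ with $|c_r(\sigma(v))|\le1-c_0\ell$ for $|r|\le r_0$. If $\kappa^2>T^2(1-\ell^2)$, the phase $\kappa r+T\log Q_r(v)$ thus has first derivative $\gg\ell|\kappa|$ in absolute value, and higher derivatives $\ll|\kappa|$. Each integration by parts saves a factor $\ell^2|\kappa|\gg|\kappa|^{1/2}$. Hence
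$$\|(1-\Pi)(\chi F(\cdot,v)Q_r(v)^{-s})\|\ll T^{-A}$$
for every amplitude $F$, and the same holds for the complex conjugate. Only the vectors with $|v|\le T$ matter in \eqref{defU} and \eqref{AFE}. Corollary \ref{glancingE} therefore gives
$$\|(1-\Pi)(\chi R)\|\le\frac{2\|\chi\Sigma^{\mathrm{gl}}\|}{|\zeta(2s)|}+2\|\chi U^{\mathrm{gl}}\|+o(1)\ll1.$$
Together with \eqref{transversal}, this proves Theorem \ref{approx}. \qed

\subsection{The mass of the approximation}

\begin{proposition}\label{mass}
Put $\mathcal M=\frac3\pi L\int W^2\int\chi^2$. For a fixed geodesic $\gamma$,
\begin{equation}\label{eq:mass}
\int\chi(r)^2\,U(\gamma(r))\overline{U(\gamma(r'))}\,dr=\bigl(1+B_\gamma(T)\bigr)J_0(\alpha)\mathcal M+o(L).
\end{equation}
Moreover, $\|\chi U\|^2\le2\mathcal M+o(L)$ uniformly in $g$.
\end{proposition}

The proof occupies the rest of this subsection.

\subsubsection{Reduction to diagonal and mirror pairs}

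Collecting the multiples of each primitive vector, we get
$$U(\gamma(r))=\sum_{u\in\cP}a(\log Q_r(u))Q_r(u)^{-s},\qquad a(x)=\frac1{\zeta(2s)}\sum_{k\ge1}k^{-2s}\,W\Bigl(\frac{x+2\log k}L\Bigr).$$
Clearly $a(x)=0$ for $x\ge(1-\delta)L$. We also have
$$a(x)=\int_{\mathrm{Im}\,\xi=-1}\widehat W(\xi)e^{-i\xi x/L}\,\frac{\zeta(2s+2i\xi/L)}{\zeta(2s)}\,d\xi.$$
The quotient is $O(L^2)$ on the whole line. Hence \eqref{zetaratio} gives, for $x\ge-L$,
\begin{equation}\label{coeff}
a(x)=W(x/L)+O(L^{-1/10}),\qquad a^{(k)}(x)\ll_k1.
\end{equation}

By Corollary \ref{glancingE}, applied with a slightly wider cutoff, it is enough to prove the proposition for $U-U^{\mathrm{gl}}$. Let $\cP'$ be the set of $u\in\cP$ which are not $\delta$-glancing and satisfy $|u|^2\le e^{r_0+1}T^{1-\delta}$. We must evaluate $\sum_{u,u'\in\cP'}I(u,u')$, where
$$I(u,u')=\int\chi(r)^2\,a(\log Q_r(u))\,\overline{a(\log Q_{r'}(u'))}\,Q_r(u)^{-s}Q_{r'}(u')^{-\overline s}\,dr\ll\frac1{|u||u'|}.$$
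By \eqref{nonstat}, only the pairs with $|\sigma(u)-\sigma(u')|\le T^{-1+\delta/4}$ matter. We call such a pair with $u\ne u'$ a \emph{mirror pair}. With $\theta=\theta(u)$ and $\theta'=\theta(u')$, we have
$$|\sigma(u)-\sigma(u')|=|\sin(\theta-\theta')\sin(\theta+\theta')|,\qquad|\sin(\theta-\theta')|+|\sin(\theta+\theta')|\ge|\sin2\theta|\gg T^{-\delta/2}.$$
For a mirror pair, one of the two sines is therefore $O(T^{-1+3\delta/4})$. It cannot be the first, which is $\gg T^{-1+\delta}$ in absolute value by \eqref{sep}. Writing $v^*=(-v_1,v_2)$, we conclude that
\begin{equation}\label{mirror}
\sin(\theta+\theta')\ll T^{-1+3\delta/4},\qquad|\det(u,u'^*)|=|u||u'||\sin(\theta+\theta')|\ll T^{-\delta/4}.
\end{equation}
By \eqref{sep} again, each $u$ has at most one mirror partner $u'$.

Now suppose that $Q_r(u')=\lambda Q_r(u)$ for all $r$, with $\lambda\asymp1$. Then \eqref{coeff} and Taylor's formula give
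\begin{equation}\label{Iuu}
I(u,u')=\lambda^{-\overline s}\int\chi(r)^2\,W\Bigl(\frac{\log Q_r(u)}L\Bigr)^2\frac{e^{i\alpha\cos2\theta_r(u)}}{Q_r(u)}\,dr+O\bigl(L^{-1/10}|u|^{-2}\bigr),
\end{equation}
where $\theta_r(u)$ is the argument of $(u_1e^{r/2},u_2e^{-r/2})$. By Lemma \ref{count}, the error terms add up to $o(L)$, and the glancing vectors can be put back into the main terms at a cost $O(1)$.

By M\"obius inversion, the number of $u\in\cP$ with $Q_r(u)\le X$ and with $\theta_r(u)$ in an arc of length $\vartheta$ is $3\pi^{-2}\vartheta X+o(X)$ as $X\to\infty$, uniformly in $r$ and $g$. For fixed $n$, these vectors $u=mg$ are also equidistributed among the classes of $m$ in $\mathbb P^1(\Z/n\Z)$. Since $\frac1\pi\int_0^\pi e^{i\alpha\cos2\theta}d\theta=J_0(\alpha)$, partial summation gives
\begin{equation}\label{diag}
\sum_{u\in\cP'}I(u,u)=J_0(\alpha)\mathcal M+o(L).
\end{equation}
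When $\alpha=0$, we have $|I(u,u')|\le\frac12(I(u,u)+I(u',u'))$. As partners are unique, the mirror pairs contribute at most as much as the diagonal. This proves the uniform bound in Proposition \ref{mass}.

\subsubsection{Mirror pairs on a rational geodesic}\label{sec:rat}

The reflection in $\gamma$ is $z\mapsto\iota\overline z$, where $\iota=g\left(\begin{smallmatrix}-1&0\\0&1\end{smallmatrix}\right)g^{-1}$, and we have $(mg)^*=m\iota g$. If $\gamma$ has the equation $a|z|^2+b\,\mathrm{Re}(z)+c=0$ with real coefficients, then $\iota$ is proportional to $\left(\begin{smallmatrix}-b&-2c\\2a&b\end{smallmatrix}\right)$. So $\gamma$ is rational exactly when $\iota$ is proportional to a rational matrix. In that case $\mathsf M=\sqrt n\,\iota$ is a primitive integer matrix of determinant $-n$, with $n$ as in Definition \ref{def:rational}.

Assume this. Then $\det(u,u'^*)\in n^{-1/2}\Z$, so by \eqref{mirror} it vanishes for a mirror pair. Conversely, let $u=mg\in\cP'$ and let $d$ be the greatest common divisor of the entries of $m\mathsf M$. The element of $\cP$ on the line of $u^*$ is $u'=\pm\sqrt n\,u^*/d$. It differs from $u$ and has $\sigma(u')=\sigma(u)$. So it is the mirror partner of $u$, unless it is too long to lie in $\cP'$, in which case $I(u,u')=0$. In either case \eqref{Iuu} holds with $\lambda=n/d^2$.

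The Smith normal form of $\mathsf M$ is $\mathrm{diag}(1,n)$. In a suitable basis of $\Z^2$ we therefore have $d=\gcd(m_1,n)$, which depends only on the class of $m$ in $\mathbb P^1(\Z/n\Z)$. Arguing as for \eqref{diag} in each class, we see that the mirror pairs contribute $\mathfrak bJ_0(\alpha)\mathcal M+o(L)$, where
\begin{equation}\label{Bavg}
\mathfrak b=\frac1{|\mathbb P^1(\Z/n\Z)|}\sum_{(m_1:m_2)\in\mathbb P^1(\Z/n\Z)}\Bigl(\frac{\gcd(m_1,n)^2}n\Bigr)^{\frac12-iT}.
\end{equation}
This is multiplicative in $n$. For $n=p^k$, the number of classes with $\gcd(m_1,n)=p^j$ is $p^k$ if $j=0$, is $p^{k-j}(1-p^{-1})$ if $0<j<k$, and is $1$ if $j=k$. The sum in \eqref{Bavg} then equals $p^{k/2}(\lambda_T(p^k)-p^{-1}\lambda_T(p^{k-2}))$. Hence $\mathfrak b=B_\gamma(T)$, which proves \eqref{eq:mass}.

The same count shows that $\gcd(m_1,n)^2/n$ has mean $1$. It is not constant when $n>1$, so Cauchy--Schwarz gives $|B_\gamma(T)|\le B_\gamma(0)<1$.

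\subsubsection{Mirror pairs on any other geodesic}\label{sec:irr}

Let $\mathcal X$ be the space of unimodular lattices in $\R^2$, with its invariant probability measure. Let $h_{\theta,Y}$ be the rotation taking $\mathbf e_\theta$ to $(1,0)$, followed by $\mathrm{diag}(Y^{-1},Y)$. We use the following consequence of the theorems of Ratner and Shah.

\begin{theorem}[Marklof--Str\"ombergsson]\label{MS}
Let $g_1,g_2\in\mathrm{SL}_2(\R)$, and suppose that $g_1g_2^{-1}$ is not proportional to a rational matrix. If $\theta$ is uniformly distributed, then the pair $(\Z^2g_1h_{\theta,Y},\Z^2g_2h_{\theta,Y})$ becomes equidistributed in $\mathcal X\times\mathcal X$ as $Y\to\infty$.
\end{theorem}

\begin{proof}
See \cite[Theorem 9]{MS14}.
\end{proof}

Let $\gamma$ be not rational. With $\mathsf J=\mathrm{diag}(-1,1)$, the reflected lattice is $\Lambda^*=\Z^2\mathsf Jg\mathsf J$, and $g(\mathsf Jg\mathsf J)^{-1}=\iota\mathsf J$. So Theorem \ref{MS} applies to $\Lambda$ and $\Lambda^*$. For fixed $H\ge1$ and $0<\epsilon<1$, let $\mathcal B$ be the set of $u\in\cP$ for which some $v\in\Lambda^*$ satisfies $H^{-1}\le|v|/|u|\le H$ and $|\det(u,v)|\le\epsilon$. We claim that
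\begin{equation}\label{density}
\limsup_{Y\to\infty}Y^{-2}\,\#\{u\in\mathcal B:Y\le|u|<2Y\}\ll_H\epsilon.
\end{equation}

For each $u$ counted here, take the arc $|\theta-\theta(u)|\le Y^{-2}/10$. These arcs are disjoint by \eqref{sep}. The lines of $u$ and $v$ make an angle $O(H/Y^2)$. So for $\theta$ in the arc, both $uh_{\theta,Y}$ and $vh_{\theta,Y}$ lie in a compact annulus $\mathcal A\subset\R^2\setminus\{0\}$ depending only on $H$, and their determinant is unchanged. Thus $(\Lambda h_{\theta,Y},\Lambda^*h_{\theta,Y})$ lies in the closed set
$$\{(\Lambda_1,\Lambda_2):|\det(x_1,x_2)|\le\epsilon\text{ for some }x_1\in\Lambda_1\cap\mathcal A,\ x_2\in\Lambda_2\cap\mathcal A\}.$$
By Siegel's mean value formula in each factor, its measure is at most the volume of $\{(x_1,x_2)\in\mathcal A^2:|\det(x_1,x_2)|\le\epsilon\}$, which is $O_H(\epsilon)$. Theorem \ref{MS} now gives \eqref{density}.

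Since partners are unique, the mirror pairs whose lengths differ by a factor larger than $H$ contribute $O(L/H)$. For large $T$, all other mirror pairs have $u\in\mathcal B$ by \eqref{mirror}. By \eqref{density} they contribute $O_H(\epsilon L)+O_{H,\epsilon,\gamma}(1)$. Let $T\to\infty$, then $\epsilon\to0$, and then $H\to\infty$. The mirror pairs contribute $o(L)$, and Proposition \ref{mass} is proved. \qed

\subsection{Proof of the main results}

Put $G=U+\varphi_T\overline U$. By Propositions \ref{cross} and \ref{mass}, and since $B_\gamma(T)$ is real,
\begin{equation}\label{Gmass}
\int\chi(r)^2\,G(\gamma(r))\overline{G(\gamma(r'))}\,dr=\frac6\pi\bigl(1+B_\gamma(T)\bigr)J_0(\alpha)L\int W^2\int\chi^2+o(L).
\end{equation}
The same two propositions give, uniformly in $g$,
\begin{equation}\label{Gbound}
\|\chi G\|^2\le\Bigl(\frac{12}\pi\int\chi^2+o(1)\Bigr)L.
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
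Apply Theorem \ref{approx} and \eqref{Gbound} with a cutoff equal to $1$ near the support of $\chi$. By Cauchy--Schwarz, replacing $G$ by $E_T$ in \eqref{Gmass} costs $O(\delta^{1/2}L)+o(L)$, where the $O$-constant is independent of $\delta$. Also $\int W^2=1+O(\delta)$. Letting $T\to\infty$ and then $\delta\to0$ proves \eqref{eq:main} for $\psi=\chi^2$. Every real $\psi\in C_c^\infty(\R)$ is a difference of two such squares, namely $\psi=\frac14(\psi+\chi_1)^2-\frac14(\psi-\chi_1)^2$ with $\chi_1=1$ on its support. The theorem follows by linearity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{uniform}]
Write $I=\gamma([0,l])$, and choose $\chi$ with $\chi^2\ge\mathbf 1_{[0,l]}$ and $\int\chi^2$ arbitrarily close to $l$. Combine Theorem \ref{approx} with \eqref{Gbound}, both of which are uniform in $g$, and let $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The formula in (1) follows from the case $\alpha=0$ of Theorem \ref{main}, on approximating the indicator function of $I$ from above and below. If $\gamma$ is rational, then $B_\gamma$ is almost periodic and $B_\gamma(0)>0$ by \eqref{Bavg}. So $B_\gamma(T)$ does not tend to $0$, which completes (1).

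For (2), choose $\alpha$ with $J_0(\alpha)<0$ and a nonzero $\psi\ge0$ supported inside a given subsegment of $I$. Since $1+B_\gamma(T)$ is bounded below by a positive constant, the left side of \eqref{eq:main} is negative for large $T$. The real form of $E_T$ thus changes sign on that subsegment. Apply this to any fixed number of disjoint subsegments.
\end{proof}

\begin{thebibliography}{CTZ13}

\bibitem[Ali22]{Ali22} D. Abou Ali, \emph{On the $L^2$-restriction norm problem for closed geodesics on the modular surface}, arXiv:2211.04983.

\bibitem[BGT07]{BGT07} N. Burq, P. G\'erard and N. Tzvetkov, \emph{Restrictions of the Laplace--Beltrami eigenfunctions to submanifolds}, Duke Math. J. 138 (2007).

\bibitem[CTZ13]{CTZ13} H. Christianson, J. Toth and S. Zelditch, \emph{Quantum ergodic restriction for Cauchy data: interior QUE and restricted QUE}, Math. Res. Lett. 20 (2013).

\bibitem[DZ13]{DZ13} S. Dyatlov and M. Zworski, \emph{Quantum ergodicity for restrictions to hypersurfaces}, Nonlinearity 26 (2013).

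\bibitem[GRS13]{GRS13} A. Ghosh, A. Reznikov and P. Sarnak, \emph{Nodal domains of Maass forms I}, Geom. Funct. Anal. 23 (2013).

\bibitem[Hum23]{Hum23} P. Humphries, \emph{Restricted arithmetic quantum unique ergodicity}, lecture slides, November 2023.

\bibitem[IK04]{IK04} H. Iwaniec and E. Kowalski, \emph{Analytic number theory}, AMS Colloquium Publications 53, 2004.

\bibitem[JM05]{JM05} M. Jutila and Y. Motohashi, \emph{Uniform bound for Hecke $L$-functions}, Acta Math. 195 (2005).

\bibitem[JN15]{JN15} D. Jakobson and F. Naud, \emph{On the nodal lines of Eisenstein series on Schottky surfaces}, arXiv:1503.06589.

\bibitem[JY19]{JY19} J. Jung and M. P. Young, \emph{Sign changes of the Eisenstein series on the critical line}, Int. Math. Res. Not. (2019).

\bibitem[LS95]{LS95} W. Luo and P. Sarnak, \emph{Quantum ergodicity of eigenfunctions on $\mathrm{PSL}_2(\Z)\backslash\HH^2$}, Publ. Math. IH\'ES 81 (1995).

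\bibitem[Mar16]{Mar16} S. Marshall, \emph{Geodesic restrictions of arithmetic eigenfunctions}, Duke Math. J. 165 (2016).

\bibitem[MS14]{MS14} J. Marklof and A. Str\"ombergsson, \emph{Power-law distributions for the free path length in Lorentz gases}, J. Stat. Phys. 155 (2014); arXiv:1310.0328.

\bibitem[MV10]{MV10} Ph. Michel and A. Venkatesh, \emph{The subconvexity problem for $\mathrm{GL}_2$}, Publ. Math. IH\'ES 111 (2010).

\bibitem[Rez04]{Rez04} A. Reznikov, \emph{Norms of geodesic restrictions for eigenfunctions on hyperbolic surfaces and representation theory}, arXiv:math/0403437.

\bibitem[RS94]{RS94} Z. Rudnick and P. Sarnak, \emph{The behaviour of eigenstates of arithmetic hyperbolic manifolds}, Comm. Math. Phys. 161 (1994).

\bibitem[SZ26]{SZ26} Q. Sun and Q. Zhang, \emph{Restricted quantum unique ergodicity under generalized Lindel\"of conjecture}, arXiv:2611.10676.

\bibitem[Tit86]{Tit86} E. C. Titchmarsh, \emph{The theory of the Riemann zeta-function}, 2nd ed., Oxford University Press, 1986.

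\bibitem[TZ13]{TZ13} J. Toth and S. Zelditch, \emph{Quantum ergodic restriction theorems: manifolds without boundary}, Geom. Funct. Anal. 23 (2013).

\bibitem[You16]{You16} M. P. Young, \emph{The quantum unique ergodicity conjecture for thin sets}, Adv. Math. 286 (2016); arXiv:1306.1554.

\bibitem[You18]{You18} M. P. Young, \emph{Equidistribution of Eisenstein series on geodesic segments}, Adv. Math. 340 (2018); arXiv:1711.03944.

\bibitem[Zag81]{Zag81} D. Zagier, \emph{The Rankin--Selberg method for automorphic functions which are not of rapid decay}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. 28 (1981).

\end{thebibliography}

\end{document}
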